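\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\Pr}{\mathop{\bf Pr\/}}
\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\eps}{\epsilon}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\List}{\mathrm{List}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\pmo}{\{-1,1\}}

\begin{document}

\title{Identifying Polynomial Threshold Functions from Their\\ Chow Parameters Takes Ackermann Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How precisely must one know the Fourier coefficients of degree at most $d$ (the \emph{Chow parameters}) of a degree-$d$ polynomial threshold function in order to identify it up to error~$\eps$? Diakonikolas and Kane~\cite{DK19} proved that some precision $\delta(\eps,d)>0$, independent of the dimension, is enough. Their bound is of Ackermann type. They conjectured that for fixed $d$ the truth is quasi-polynomial, as it is for halfspaces.

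We refute this conjecture for every $d\geq 2$, and show that Ackermann growth is necessary. We prove that $\log(1/\delta(\eps,d))\geq A_d(\lfloor\log(1/\eps)\rfloor-9)-2$, where $A_d$ is the $d$th level of the Ackermann hierarchy. Thus $1/\delta$ is at least exponential in $1/\eps$ for $d=2$, and at least a tower for $d=3$. For each fixed $\eps<1/2$, no primitive recursive function of $d$ bounds it.

We then show that, with one more degree, both of the functions being confused can be polynomial threshold functions. This gives a $2^{\Omega(n)}$ lower bound for learning degree-$4$ threshold functions with restricted focus of attention, already for error $2^{-O(\log^* n)}$.

In the critical index analysis of Gopalan, O'Donnell, Wu and Zuckerman~\cite{GOWZ10}, a sum of general independent random variables with decaying norms acts like a decision list. We prove a converse that forces the norms to decay, and apply it recursively to summands that are themselves polynomials.
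\end{abstract}

\section{Introduction}

A \emph{polynomial threshold function} (PTF) of degree $d$ is a function $f:\pmo^n\to\pmo$ of the form $f=\sgn(p)$, where $p$ is a real polynomial of degree at most $d$. The PTFs of degree $1$ are the halfspaces. PTFs are basic objects in circuit complexity, in the theory of voting, and in learning theory. A classical theorem of Chow~\cite{Cho61}, extended to higher degree by Bruck~\cite{Bru90}, says that a degree-$d$ PTF is determined among all Boolean functions by its Fourier coefficients $\widehat f(S)$ with $|S|\leq d$. These numbers are its \emph{degree-$d$ Chow parameters}.

This paper is about what remains of Chow's theorem when the parameters are known only approximately.

\begin{definition}
For $f,g:\pmo^n\to\pmo$, let
\[
\dist(f,g)=\Pr[f\neq g],\qquad
\Chow_d(f,g)=\Bigl(\sum_{|S|\leq d}\bigl(\widehat f(S)-\widehat g(S)\bigr)^2\Bigr)^{1/2}.
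\]
Let $\delta(\eps,d)$ be the infimum of $\Chow_d(f,g)$ over all $n$, all degree-$d$ PTFs $f$, and all Boolean $g$ with $\dist(f,g)\geq\eps$.
\end{definition}

A lower bound on $\delta(\eps,d)$ is called a \emph{robust Chow theorem}. Such theorems have several uses. They show that a voting rule can be reconstructed from estimates of the voters' power indices. They bound the number of examples needed by a learner who sees only $d$ attributes of each example~\cite{BD98}. They also yield approximations of PTFs with small integer weights, and learning algorithms that tolerate adversarial noise~\cite{DDFS14,DK19}. In each case the quality of the result is governed by $1/\delta(\eps,d)$.

\subsection{Previous work}

For halfspaces, Goldberg~\cite{Gol06} and Servedio~\cite{Ser07} proved robust Chow theorems with bounds that depend on $n$. O'Donnell and Servedio~\cite{OS11} removed this dependence, showing that $1/\delta(\eps,1)\leq 2^{\widetilde O(1/\eps^2)}$. De, Diakonikolas, Feldman and Servedio~\cite{DDFS14} improved the bound to $(1/\eps)^{O(\log^2(1/\eps))}$.

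Diakonikolas and Kane~\cite{DK19} proved that $\delta(\eps,d)>0$ for every $\eps>0$ and every $d$. The bound on $1/\delta(\eps,d)$ that comes from their proof lies at level $d+O(1)$ of the Ackermann hierarchy. They conjectured that for constant $d$ the correct dependence on $1/\eps$ is quasi-polynomial.

The known examples agreed with this conjecture. They come from functions of about $\log(1/\eps)$ variables that need large integer weights, such as those of H{\aa}stad~\cite{Has94} for $d=1$ and Podolskii~\cite{Pod09} for larger $d$. For fixed $d$, every degree-$d$ PTF on $m$ variables has integer weights of size $2^{O(m^d\log m)}$, so such examples give only quasi-polynomial bounds. We know of no stronger lower bound on $1/\delta(\eps,d)$ in earlier work.

\subsection{Recent related work}

Chen~\cite{Che26} studies the degree at which a \emph{random} Boolean function is determined by its low-degree Fourier coefficients. Klivans, Stavropoulos, Tikhonov and Vasilyan~\cite{KSTV26} give noise-tolerant learning algorithms by methods that use entire examples. Our lower bounds concern only the information in the Chow parameters, and place no limit on such algorithms.

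\subsection{Our Results}

We index the Ackermann hierarchy as follows. For $k\geq1$ and $d\geq 2$,
\[
A_1(k)=2k,\qquad A_d(1)=2,\qquad A_d(k+1)=A_{d-1}(A_d(k)).
\]
Thus $A_2(k)=2^k$, and $A_3(k)$ is a tower of $k$ twos. It is a standard fact that no primitive recursive function of $d$ bounds $A_d(3)$.

\subsubsection{The robust Chow theorem needs Ackermann bounds}

Our main theorem says that each additional degree costs one level of the hierarchy.

\begin{theorem}\label{thm:main}
Let $d\geq2$, $k\geq1$ and $n=3^{d+2}A_d(k)$. There are a degree-$d$ PTF $f$ and a Boolean function $g$ on $\pmo^n$ such that
\[
\dist(f,g)\geq 2^{-k-9}\qquad\text{and}\qquad \Chow_d(f,g)\leq 4\cdot 2^{-A_d(k)}.
\]
\end{theorem}

Taking $k=\lfloor\log(1/\eps)\rfloor-9$ gives the following.

\begin{corollary}
For $d\geq2$ and $0<\eps\leq2^{-10}$ we have
\[
\log\bigl(1/\delta(\eps,d)\bigr)\geq A_d\bigl(\lfloor\log(1/\eps)\rfloor-9\bigr)-2.
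\]
In particular, $1/\delta(\eps,2)\geq 2^{\Omega(1/\eps)}$ as $\eps\to0$, and $1/\delta(\eps,3)$ is at least a tower of twos of height $\log(1/\eps)-O(1)$.
\end{corollary}

So the quasi-polynomial conjecture fails for every $d\geq2$, and the bound of~\cite{DK19} is optimal up to an additive constant in the level. We do not determine that constant.

Allowing a polynomial or quasi-polynomial dependence on $n$ does not rescue the conjecture. For fixed $d$, the Chow distance in Theorem~\ref{thm:main} is $2^{-\Omega(n)}$. Meanwhile $\dist(f,g)$ is $\Omega(1/n)$ for $d=2$, and is at least $2^{-\log^*n-9}$ for $d=3$.

For halfspaces, the robust Chow theorem is a good route to approximators of low weight~\cite{DDFS14}. In higher degree the two problems behave very differently, since $\eps$-approximators of weight $n^d\cdot 2^{(d/\eps)^{O(d)}}$ always exist~\cite{DSTW14}.

When the degree grows, the two functions can be almost uncorrelated.

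\begin{theorem}\label{thm:const}
For every $0<\eps<1/2$ there is an integer $m$ such that $\delta(\eps,md)\leq 8m\cdot2^{-A_d(3)}$ for all $d\geq2$. Hence $1/\delta(\eps,d)$ is not bounded by any primitive recursive function of $d$.
\end{theorem}

\subsubsection{Two threshold functions with close parameters}

A learner only needs to tell PTFs from other PTFs, and one might hope that this takes far less precision. We show that our lower bound survives with the loss of one level.

\begin{theorem}\label{thm:pair}
Let $d,k,n$ be as in Theorem~\ref{thm:main}. There are two PTFs $F,G$ of degree $d+1$ on $\pmo^n$ such that
\[
\dist(F,G)\geq 2^{-k-9}\qquad\text{and}\qquad \Chow_{d+1}(F,G)\leq 4\cdot 2^{-A_d(k)}.
\]
\end{theorem}

In the uniform-distribution \emph{$D$-RFA} (restricted focus of attention) model~\cite{BD98}, the learner names at most $D$ coordinates before each example is drawn. It then sees those coordinates of a fresh uniform point, together with the label of the point. By~\cite{DK19}, degree-$D$ PTFs can be learned in this model from $n^{O(D)}\cdot C(\eps,D)$ examples. It follows from Theorem~\ref{thm:pair} that the factor $C(\eps,D)$ must have Ackermann growth, whatever algorithm is used.

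\begin{corollary}\label{cor:rfa}
Let $d,k,n$ be as in Theorem~\ref{thm:main}. Suppose an algorithm learns every PTF of degree $d+1$ on $\pmo^n$ in the $(d+1)$-RFA model, to error less than $2^{-k-10}$ with probability at least $2/3$, using at most $T$ examples. Then $T\geq 2^{A_d(k)}/6$. For fixed $d$, this is $2^{\Omega(n)}$.
\end{corollary}

\paragraph{Notation:}
Functions on the cube are regarded as random variables under the uniform distribution, and polynomials are multilinear. We write $\|q\|_1=\E|q|$ and $\|q\|_2=\E[q^2]^{1/2}$. The part of the Fourier expansion of $q$ of degree at most $d$ is $q^{\leq d}$, and $q^{=d}$ and $q^{<d}$ are defined likewise. Thus $\Chow_d(f,g)=\|(f-g)^{\leq d}\|_2$. We write $s_+=\max(s,0)$ and set $\sgn(0)=1$. Logarithms are in base $2$.

\paragraph{Organization:}
Section~\ref{sec:overview} outlines the argument and its relation to earlier work. Section~\ref{sec:hard} defines hard functions, and Section~\ref{sec:decay} proves the converse to the critical index theorem. We describe the list construction in Section~\ref{sec:list} and analyze its iterates in Section~\ref{sec:iterate}. Theorems~\ref{thm:main} and~\ref{thm:const} are proved in Section~\ref{sec:chow}. Theorem~\ref{thm:pair} and Corollary~\ref{cor:rfa} are proved in Section~\ref{sec:pair}.

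\section{Overview of the main results}\label{sec:overview}

The proof of Theorem~\ref{thm:main} has four steps.
\begin{enumerate}
\item Replace the Chow distance by the least norm of a polynomial that has small hinge loss with respect to $f$.
\item Take $f$ to be a decision list whose outputs are PTFs of degree $d-1$. By symmetry, we need only consider polynomials that are sums of independent terms, one for each entry of the list.
\item Show that the norm of each term forces a much larger norm on the term above it.
\item Choose the entries of the list recursively, so that the bound for degree $d$ is an iterate of the bound for degree $d-1$.
\end{enumerate}

\subsection{Certificates of robustness}

Suppose that $q$ has degree at most $d$ and that its \emph{hinge loss} $\E[(t-fq)_+]$ is at most $1$. For any Boolean $g$, restricting the expectation to the event $f\neq g$ gives
\[
t\cdot\dist(f,g)\leq 1+\tfrac12\E[(f-g)q]\leq 1+\tfrac12\Chow_d(f,g)\,\|q\|_2 .
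\]
So a polynomial of small loss and small norm certifies a robust Chow theorem for $f$, with $\eps$ about $1/t$. Conversely, if there is no such polynomial, convex optimization produces a function $g$ that violates the theorem. We obtain $g$ from a polynomial clipped to $[-1,1]$. The use of clipped polynomials to match Chow parameters is due to~\cite{TTV09,DDFS14}.

\subsection{The critical index in reverse}

Servedio's critical index~\cite{Ser07} splits a halfspace into a head, along which the norm decays geometrically, and a regular tail. Gopalan, O'Donnell, Wu and Zuckerman~\cite{GOWZ10} showed that the summands need not be weighted bits: any independent hypercontractive random variables will do. Their proof scans the head from the largest summand down. Each block has a constant chance of outweighing everything below it, so the sum behaves like a decision list.

Our argument has a similar picture and similar generality, although we do not invoke their theorem itself. Since the summands can be general random variables, they can be polynomials in disjoint sets of variables. Our implication runs in reverse. We fix a decision list, and ask how fast the norms of the summands \emph{must} decay for the sum to have small hinge loss.

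Geometric decay makes it unlikely that the lower terms overturn the leading one. The hinge loss, however, also charges for the amount by which they do so. Informally, suppose the $j$th term has size $M_j$ and, when it is switched on, has density about $1/M_j$ near zero. The term below it overturns it with probability about $M_{j-1}/M_j$, at a cost of about $M_{j-1}$. Bounded loss therefore forces $M_j\gtrsim M_{j-1}^2$. A list can have about $\log(1/\eps)$ entries that are each reached with probability at least $\eps$. Squaring this many times gives $2^{\Omega(1/\eps)}$, which is the case $d=2$. The same repeated squaring appears in Khachiyan's semidefinite programs with very large solutions (see~\cite{PT24}).

\subsection{Recursion on the degree}

For $d=3$ we use the quadratic examples as the entries of the list. The term below entry $j$ now forces that entry to have relative loss about $1/M_{j-1}$. By the case $d=2$ this requires $M_j\geq2^{\Omega(M_{j-1})}$, and we get a tower. Each further degree iterates the previous bound in the same way.

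To make this rigorous we must exclude polynomials with cross terms that cancel the lower entries. We do so by symmetrization~\cite{MP69}. The base of the recursion is the greater-than function, and exponential weight bounds for functions of this kind are classical~\cite{MK61,Bei94}. The closest earlier construction that we know is Podolskii's~\cite{Pod09}, which combines an ordering of monomials with symmetrization over $d$ groups of variables to bound the weights of exact representations. The new feature here is that the entries of the list have very different sizes: each is built for the accuracy that the entry below it imposes.

\section{Hard Functions}\label{sec:hard}

\begin{definition}
Suppose the variables are partitioned into $d$ \emph{groups}. A \emph{$d$-form} is a polynomial in which every monomial contains exactly one variable from each group. A Boolean function is \emph{$d$-linear} if it equals $\sgn(p)$ for a $d$-form $p$ that has no zero on the cube. We regard the constant $1$, on no variables, as $0$-linear.
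\end{definition}

A $d$-linear function is a PTF of degree $d$. It changes sign when all the variables in one group are negated.

\begin{definition}
Let $t,M>0$. A $d$-linear function $f$ is \emph{$(t,M)$-hard} if every polynomial $q$ of degree at most $d$ with $\E[(t-fq)_+]\leq1$ has $\|q\|_1\geq M$.
\end{definition}

The polynomial $q$ in this definition need not be a $d$-form. The next proposition lets us impose the symmetries of $f$ on it.

\begin{proposition}\label{prop:sym}
Let $\sigma$ be a map of the cube that permutes the variables and negates some of them. Suppose $f\circ\sigma=sf$, where $s\in\pmo$. Given $q$, let $q'=\frac12(q+s\cdot q\circ\sigma)$. Then $\deg q'\leq\deg q$, $\|q'\|_1\leq\|q\|_1$, and $\E[(t-fq')_+]\leq\E[(t-fq)_+]$ for every $t$.
\end{proposition}
\begin{proof}
The map $\sigma$ preserves degrees and the uniform distribution. We have $fq'=\frac12\bigl(fq+(fq)\circ\sigma\bigr)$, and the functions $u\mapsto|u|$ and $u\mapsto(t-u)_+$ are convex.
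\end{proof}

If $\sigma$ only negates variables, then $q'$ keeps the monomials of $q$ that $\sigma$ multiplies by $s$, and loses all the others.

\section{Forced Decay for Sums of Independent Random Variables}\label{sec:decay}

In this section there are no polynomials, and the summands are arbitrary real random variables.

\begin{definition}
A \emph{selector sequence} of length $r$ consists of independent random variables $x_1,\dots,x_r$, where $x_1$ is a uniform sign and each $x_j$ with $j\geq2$ is the average of two independent uniform signs. Its \emph{leading index} $J$ is the largest $j$ with $x_j\neq0$.
\end{definition}

For $j\geq 2$, the variable $x_j$ is $0$ with probability $1/2$, and takes each of the values $\pm1$ with probability $1/4$. Hence
\begin{equation}\label{eq:J}
\Pr[J=1]=2^{1-r},\qquad \Pr[J=j]=2^{j-r-1}\geq 2^{1-r}\quad(2\leq j\leq r).
\end{equation}

Let $u_1,\dots,u_r$ be integrable random variables, independent of each other and of the selector sequence. For $0\leq j\leq r$ put
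\[
z_j=x_1u_1+\dots+x_ju_j,\qquad \tau_j=\E|z_j|.
\]
We think of $z_r$ as an attempt to compute the decision list $x_J$ with a margin. The following theorem says that each $u_j$ must then clear a margin as large as the norm of everything below it.

\begin{theorem}\label{thm:decay}
For $1\leq j\leq r$ we have $\tau_j\geq\frac12\E|u_j|$. Moreover, if $\E[(t-x_Jz_r)_+]\leq2^{-r}$, then
\[
\E[(t+\tau_{j-1}-u_j)_+]\leq1\qquad\text{for all }1\leq j\leq r.
\]
\end{theorem}
\begin{proof}
The random variable $z_{j-1}$ is symmetric, as one sees by negating $x_1,\dots,x_{j-1}$. It is also independent of $(u_j,x_j,\dots,x_r)$. Jensen's inequality applied to $z_{j-1}$ gives $\tau_j\geq\E|x_ju_j|\geq\frac12\E|u_j|$.

The event $J=j$ depends only on $x_j,\dots,x_r$, and on this event $x_Jz_r=u_j+x_jz_{j-1}$. So, conditioned on $J=j$, the random variable $x_Jz_r$ is distributed as $u_j-s|z_{j-1}|$, where $s$ is an independent uniform sign. We keep only the contribution of $J=j$ and $s=1$. By~\eqref{eq:J},
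\[
2^{-r}\geq\E[(t-x_Jz_r)_+]\geq 2^{1-r}\cdot\tfrac12\cdot\E\bigl[(t+|z_{j-1}|-u_j)_+\bigr].
\]
Since $z_{j-1}$ is independent of $u_j$, Jensen's inequality shows that the last expectation is at least $\E[(t+\tau_{j-1}-u_j)_+]$.
\end{proof}

To start the recursion we need a sharper estimate for constant summands.

\begin{lemma}\label{lem:const}
Suppose $r\geq2$ and each $u_j$ is a constant $c_j$. If $\E[(2^r-x_Jz_r)_+]\leq1$, then $\tau_r\geq2^{2r-3}$.
\end{lemma}
\begin{proof}
Let $B_j$ be the event that $J=j$ and $x_i=-x_j$ for all $i<j$. These events are disjoint, and on $B_j$ we have $x_Jz_r=c_j-\sum_{i<j}c_i$. For $j\geq2$,
\[
\Pr[B_j]=2^{j-r-1}\cdot\tfrac12\cdot4^{-(j-2)}=2^{2-r-j},
\]
and the formula $\Pr[B_j]=2^{2-r-j}$ also holds for $j=1$.

Put $w_j=2^{1-r-j}$ for $j<r$, and $w_r=2^{2-2r}$. Then $0\leq w_j\leq\Pr[B_j]$. Also $\sum_{j>i}w_j=w_i$ for $1\leq i<r$, and $\sum_jw_j=2^{1-r}$. Therefore
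\[
1\geq\sum_{j=1}^r w_j\Bigl(2^r-c_j+\sum_{i<j}c_i\Bigr)=2-w_rc_r,
\]
because the coefficient of every $c_i$ with $i<r$ cancels. Thus $c_r\geq2^{2r-2}$, and $\tau_r\geq c_r/2$ by Theorem~\ref{thm:decay}.
\end{proof}

\section{The List Construction}\label{sec:list}

Let $d\geq1$, and let $f_1,\dots,f_r$ be $(d-1)$-linear functions on disjoint sets of variables $Y_1,\dots,Y_r$. Introduce $2r-1$ new \emph{selector variables} $a_1,a_2,b_2,\dots,a_r,b_r$. Put $x_1=a_1$, and $x_j=(a_j+b_j)/2$ for $j\geq2$. This is a selector sequence. With $J$ its leading index, define
\[
\List(f_1,\dots,f_r)=x_J\,f_J(Y_J).
\]

This function is $d$-linear. For $i<d$, its $i$th group is the union of the $i$th groups of the $Y_j$. Its last group consists of the selector variables. If $f_j=\sgn(p_j)$, where $p_j$ is a $(d-1)$-form with no zero on the cube, then for large $R$ the $d$-form $\sum_jR^jx_jp_j(Y_j)$ has no zero and has sign $x_Jf_J(Y_J)$.

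The symmetries of a list rule out all cross terms.

\begin{lemma}\label{lem:normal}
Let $f=\List(f_1,\dots,f_r)$, and let $q$ have degree at most $d$. There are polynomials $q_j(Y_j)$ of degree at most $d-1$ such that $q'=\sum_jx_jq_j(Y_j)$ satisfies $\|q'\|_1\leq\|q\|_1$ and $\E[(t-fq')_+]\leq\E[(t-fq)_+]$ for every $t$.
\end{lemma}
\begin{proof}
We apply Proposition~\ref{prop:sym} to three kinds of symmetries in turn.

First, negating any one of the $d$ groups negates $f$. After we apply these $d$ symmetries, every remaining monomial has odd degree in every group. Its total degree is at most $d$, so it contains exactly one variable from each group.

Second, fix $j\leq r$ and $i<d$. Negate the selector variables with index $j$, together with the $i$th group of $Y_j$. This negates both $x_j$ and $f_j$, so it fixes $f$. Consider a monomial whose selector variable has index $j$ and whose variable from group $i$ lies outside $Y_j$. It changes sign, so it is deleted. After we do this for all $i$ and $j$, the polynomial has the form
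\[
a_1\alpha_1(Y_1)+\sum_{j\geq2}\bigl(a_j\alpha_j(Y_j)+b_j\beta_j(Y_j)\bigr),
\]
where the $\alpha_j$ and $\beta_j$ are $(d-1)$-forms.

Third, exchanging $a_j$ and $b_j$ fixes $f$. Applying this symmetry replaces the $j$th term by $x_j(\alpha_j+\beta_j)$ and leaves the other terms alone.
\end{proof}

\section{Analyzing the List Construction}\label{sec:iterate}

\subsection{Analysis for a single list}

Let $\GT_r=\List(1,\dots,1)$, with $r$ entries. This halfspace on $2r-1$ variables is a form of the greater-than function. Lemmas~\ref{lem:normal} and~\ref{lem:const} immediately give the following.

\begin{proposition}\label{prop:base}
For $r\geq2$, the function $\GT_r$ is $(2^r,2^{2r-3})$-hard.
\end{proposition}

In higher degree, a list composes the hardness of its entries.

\begin{proposition}\label{prop:compose}
Let $d\geq2$, and let $f_1,\dots,f_r$ be $(d-1)$-linear.
\begin{enumerate}
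\item If $f_1$ is $(t,M)$-hard, then so is $\List(f_1)$.
\item Let $t_0,\dots,t_r>0$. If each $f_j$ is $(t_{j-1},2t_j)$-hard, then $\List(f_1,\dots,f_r)$ is $(2^rt_0,\,2^rt_r)$-hard.
\end{enumerate}
\end{proposition}
\begin{proof}
For the first part, $\List(f_1)=a_1f_1$. By Lemma~\ref{lem:normal} it is enough to consider $q=a_1q_1$. This polynomial has the same norm as $q_1$, and its loss with respect to $a_1f_1$ is the loss of $q_1$ with respect to $f_1$.

For the second part, let $f=\List(f_1,\dots,f_r)$, and suppose $\deg q\leq d$ and $\E[(2^rt_0-fq)_+]\leq1$. By Lemma~\ref{lem:normal} we may assume that
\[
q=2^r\sum_{j=1}^rx_jq_j(Y_j),\qquad \deg q_j\leq d-1.
\]
Put $u_j=f_jq_j$ and $x_j'=x_jf_j$. For every fixing of $Y_1,\dots,Y_r$, the sequence $(x_j')$ is a selector sequence with leading index $J$. Hence it is independent of $(u_j)$. The $u_j$ are independent of each other because the $Y_j$ are disjoint.

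We apply Theorem~\ref{thm:decay} to $(x'_j)$ and $(u_j)$. In its notation, $f=x'_J$ and $q=2^rz_r$, so $\E[(t_0-x_J'z_r)_+]\leq2^{-r}$. For every $j$ we obtain
\begin{equation}\label{eq:step}
\E[(t_0+\tau_{j-1}-f_jq_j)_+]\leq1\qquad\text{and}\qquad\tau_j\geq\tfrac12\|q_j\|_1 .
\end{equation}

We show by induction that $\tau_j\geq t_j$ for $1\leq j\leq r$. We have $t_0+\tau_{j-1}\geq t_{j-1}$, trivially if $j=1$ and by the induction hypothesis otherwise. So~\eqref{eq:step} gives $\E[(t_{j-1}-f_jq_j)_+]\leq1$. The hardness of $f_j$ gives $\|q_j\|_1\geq2t_j$, and then~\eqref{eq:step} gives $\tau_j\geq t_j$. Finally, $\|q\|_1=2^r\tau_r\geq2^rt_r$.
\end{proof}

\subsection{Analysis for iterated lists}

We define $d$-linear functions $H_{d,k}$ for $d\geq1$ and $k\geq0$. Let $H_{1,k}=\GT_{k+6}$. For $d\geq2$ and $k\geq1$, let
\begin{align*}
H_{d,0}&=\List(H_{d-1,0}),\\
H_{d,k}&=\List\bigl(H_{d-1,0},\ H_{d-1,A_d(1)},\ \dots,\ H_{d-1,A_d(k-1)}\bigr).
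\end{align*}
The second list has $k$ entries, each on its own variables.

\begin{theorem}\label{thm:hard}
Let $d\geq2$, $k\geq1$ and $t=2^{k+6}$. Then $H_{d,k}$ is $(t,\,t\cdot2^{A_d(k)})$-hard, and it has at most $3^{d+1}A_d(k)$ variables.
\end{theorem}
\begin{proof}
Say that a function \emph{lifts $k$ to $\ell$} if it is $(2^{k+6},2^{\ell+7})$-hard. It then also lifts $k$ to every smaller value of $\ell$. By Proposition~\ref{prop:base}, $H_{1,k}$ lifts $k$ to $2k+2$. By the first part of Proposition~\ref{prop:compose}, $H_{d,0}$ therefore lifts $0$ to $2$ for every $d$. The second part, with $t_j=2^{k_j+6}$, reads as follows: if each $f_j$ lifts $k_{j-1}$ to $k_j$, then $\List(f_1,\dots,f_r)$ lifts $k_0+r$ to $k_r+r-1$.

We show by induction on $d$ that $H_{d,k}$ lifts $k$ to $A_d(k)$ for all $k\geq1$. We have just seen this for $d=1$. For $d\geq2$, put $k_0=0$, and $k_j=A_d(j)$ for $j\geq 1$. The $j$th entry of $H_{d,k}$ is $H_{d-1,k_{j-1}}$. The first entry lifts $0$ to $2=k_1$. For $j\geq2$, the induction hypothesis says that the $j$th entry lifts $k_{j-1}$ to $A_{d-1}(k_{j-1})=k_j$. So $H_{d,k}$ lifts $k$ to $A_d(k)+k-1$. This completes the induction, and it is exactly the hardness claimed in the theorem.

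It remains to bound the number $n_{d,k}$ of variables of $H_{d,k}$. An induction on $d$ shows that $A_d(k)\geq2k$, and that $A_d(k+1)\geq2A_d(k)$ for $d\geq2$. We have $n_{d,0}=d+10$, and $n_{1,k}=2k+11\leq9A_1(k)$ for $k\geq1$.

Now let $d\geq2$. The $j$th entry of $H_{d,k}$ has at most $3^dA_d(j)$ variables. For $j=1$ this is the inequality $d+9\leq2\cdot3^d$, and for $j\geq2$ it holds by induction on $d$. Hence
\[
n_{d,k}\leq2k+3^d\sum_{j=1}^kA_d(j)\leq(1+2\cdot3^d)A_d(k)\leq3^{d+1}A_d(k).\qedhere
\]
\end{proof}

\section{From Hard Functions to Close Chow Parameters}\label{sec:chow}

We first find a bounded function with nearly the Chow parameters of a hard function, and then round it to a Boolean function.

\subsection{A clipped polynomial}

Let $\clip(s)=\max(-1,\min(1,s))$.

\begin{lemma}\label{lem:clip}
Let $f$ be $d$-linear and $(t,tW)$-hard. There is a polynomial $q$ of degree at most $d$ such that
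\[
\bigl\|(f-\clip(q))^{\leq d}\bigr\|_2\leq\frac3W\qquad\text{and}\qquad \frac1{2t}\leq1-\E[f\cdot\clip(q)]\leq1.
\]
\end{lemma}
\begin{proof}
Let $h(s)=1-\clip(s)$, and define
\[
L(s)=\begin{cases}0&\text{if }s\geq1,\\ (1-s)^2/2&\text{if }|s|\leq1,\\ -2s&\text{if }s\leq-1.\end{cases}
\]
The function $L$ is nonnegative and continuously differentiable, with $L'=-h$. Checking the three ranges gives
\begin{equation}\label{eq:L}
(\tfrac12-s)_+\leq L(s)\leq(1-s)h(s)\qquad\text{and}\qquad h(s)^2\leq2L(s).
\end{equation}

Put $\lambda=9/W^2$. Among the polynomials of degree at most $d$, let $q$ minimize
\[
\Phi(q)=\E[L(fq)]+\tfrac\lambda2\|q\|_2^2 .
\]
A minimizer exists, since $\Phi$ is continuous and tends to infinity with $\|q\|_2$. From $\Phi(q)\leq\Phi(0)=1/2$ we get $\|q\|_2\leq W/3$ and $\E[L(fq)]\leq1/2$. The gradient of $\Phi$ vanishes at $q$, and $f\cdot h(fq)=f-\clip(q)$. Therefore
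\begin{equation}\label{eq:grad}
(f-\clip(q))^{\leq d}=\bigl(f\cdot h(fq)\bigr)^{\leq d}=\lambda q .
\end{equation}
Since $\lambda\|q\|_2\leq3/W$, the first claim follows.

Let $\eta=\E[h(fq)]=1-\E[f\cdot\clip(q)]$. By~\eqref{eq:L} we have $\eta^2\leq2\E[L(fq)]\leq1$. For the lower bound on $\eta$, take the inner product of~\eqref{eq:grad} with $q$ to get $\E[fq\cdot h(fq)]=\lambda\|q\|_2^2\geq0$. Then~\eqref{eq:L} gives
\[
\E[(\tfrac12-fq)_+]\leq\E[(1-fq)\,h(fq)]\leq\eta .
\]
Suppose $\eta<1/(2t)$. Then $Q=2tq$ satisfies $\E[(t-fQ)_+]\leq1$, while $\|Q\|_1\leq2t\|q\|_2<tW$. This contradicts the hardness of $f$.
\end{proof}

\subsection{Rounding, and the proof of Theorem~\ref{thm:main}}\label{sec:round}

Write $A=A_d(k)$. Let $f=H_{d,k}$, $t=2^{k+6}$ and $W=2^A$. By Theorem~\ref{thm:hard}, Lemma~\ref{lem:clip} applies to $f$. Let $q$ be the polynomial it provides. We round $\clip(q)$ using noise that is invisible in degree $d$.

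Put $\ell=A+8$. Let $\chi_1,\dots,\chi_\ell$ be products of $d+1$ new variables each, with no variable used twice. Define
\begin{equation}\label{eq:g}
N=\sum_{i=1}^{\ell}2^{-i}\chi_i,\qquad g=\sgn(q+N).
\end{equation}
Let $\bar g$ be the average of $g$ over the new variables.

The random variable $N$ is uniform on the midpoints of $2^\ell$ equal subintervals of $[-1,1]$. So the probability that it lies in any given half-line is within $2^{-\ell-1}$ of the corresponding probability for a uniform $U\in[-1,1]$. Since $\E[\sgn(s+U)]=\clip(s)$, we have
\begin{equation}\label{eq:round}
|\bar g-\clip(q)|\leq2^{-\ell}\quad\text{everywhere.}
\end{equation}

The function $g$ depends on the new variables only through $\chi_1,\dots,\chi_\ell$. Thus every monomial of $g$ that contains a new variable has degree at least $d+1$, and $g^{\leq d}=\bar g^{\leq d}$. By Lemma~\ref{lem:clip} and~\eqref{eq:round},
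\[
\Chow_d(f,g)\leq 3\cdot2^{-A}+2^{-\ell}\leq4\cdot2^{-A}.
\]
Next, $\dist(f,g)=\frac12(1-\E[f\bar g])$, and $\ell\geq k+8$. So the same two estimates give
\begin{equation}\label{eq:dist}
2^{-k-9}\leq\frac1{4t}-2^{-\ell-1}\leq\dist(f,g)\leq\frac12+2^{-\ell-1}\leq\frac34 .
\end{equation}

Since $A\geq2$ and $d\geq2$, the number of variables used is at most
\[
3^{d+1}A+(d+1)(A+8)\leq\bigl(3^{d+1}+5(d+1)\bigr)A\leq2\cdot3^{d+1}A<n .
\]
Adding unused variables changes neither distance. This proves Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:const}}

Take $f$ and $g$ from Section~\ref{sec:round} with $k=3$, and let $\gamma=\Chow_d(f,g)\leq4\cdot2^{-A_d(3)}$. By~\eqref{eq:dist} we have $|\E[fg]|\leq1-2^{-11}$. Choose $m$, depending only on $\eps$, so that $(1-2^{-11})^m\leq1-2\eps$. Let $f^{\otimes m}$ and $g^{\otimes m}$ be the products of $m$ copies of $f$ and of $g$ on disjoint blocks of variables. Then $f^{\otimes m}$ is a PTF of degree $md$, and
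\[
\dist(f^{\otimes m},g^{\otimes m})=\tfrac12\bigl(1-\E[fg]^m\bigr)\geq\eps .
\]

Every monomial of $f$ has odd degree in each of its $d$ groups. Hence $f^{<d}=0$, and so $\|g^{<d}\|_2\leq\gamma$. A monomial of total degree at most $md$ either has degree exactly $d$ in every block, or has degree less than $d$ in some block.

The monomials of the first kind contribute $(f^{=d})^{\otimes m}-(g^{=d})^{\otimes m}$ to $f^{\otimes m}-g^{\otimes m}$. Replacing one factor at a time shows that this has $2$-norm at most $m\gamma$. The function $f^{\otimes m}$ has no monomials of the second kind, and those of $g^{\otimes m}$ have total squared weight at most $m\gamma^2$. Therefore $\Chow_{md}(f^{\otimes m},g^{\otimes m})\leq2m\gamma\leq8m\cdot2^{-A_d(3)}$.\qed

\section{Two Threshold Functions with Close Chow Parameters}\label{sec:pair}

The function $g$ in~\eqref{eq:g} is itself a PTF of degree $d+1$. With one more variable we can switch between $f$ and $g$ without raising the degree any further.

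\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Let $f,g,q,N$ be as in Section~\ref{sec:round}. They involve fewer than $n$ variables, so there is an unused variable $v$. Write $f=\sgn(p)$, where the $d$-form $p$ is scaled so that $|p|\geq1$ on the cube. Define
\[
F=\sgn\Bigl(\frac{1+v}2\,p+\frac{1-v}2\,q+N\Bigr),\qquad
G=\sgn\Bigl(\frac{1-v}2\,p+\frac{1+v}2\,q+N\Bigr).
\]
Both are PTFs of degree $d+1$. Since $|N|<1$, we have $\sgn(p+N)=f$. So $(F,G)=(f,g)$ when $v=1$, and $(F,G)=(g,f)$ when $v=-1$. Hence $F-G=v(f-g)$. It follows that $\dist(F,G)=\dist(f,g)$ and $\Chow_{d+1}(F,G)=\Chow_d(f,g)$.
\end{proof}

\subsection{Hardness of learning with restricted focus of attention}

\begin{proof}[Proof of Corollary~\ref{cor:rfa}]
Let $F,G$ be as in Theorem~\ref{thm:pair}. Suppose the learner names a set $S$ of at most $d+1$ coordinates. Let $F_S$ and $G_S$ be the conditional expectations of $F$ and $G$ given these coordinates. The total variation distance between the resulting examples for the targets $F$ and $G$ is
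\[
\tfrac12\|F_S-G_S\|_1\leq\tfrac12\|F_S-G_S\|_2\leq\tfrac12\Chow_{d+1}(F,G)\leq2\cdot2^{-A_d(k)} .
\]
Couple the runs on $F$ and on $G$ one example at a time, with the same internal randomness. This applies even if the sets $S$ are chosen adaptively. It shows that the two output distributions are within $2T\cdot2^{-A_d(k)}$ in total variation.

No hypothesis has error less than $2^{-k-10}$ with respect to both $F$ and $G$. So the output is that close to $F$ with probability at least $2/3$ when the target is $F$, and at most $1/3$ when the target is $G$. Hence $2T\cdot2^{-A_d(k)}\geq1/3$.
\end{proof}

\end{document}
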